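# BRST operators for $\mathcal W$-algebras and the spectrum of $\mathcal W$-gravity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a local nilpotent BRST operator for $\mathcal W[\mathfrak g]$ matter coupled to $\mathcal W[\mathfrak g]$ gravity exists for every simple simply-laced $\mathfrak g$, the total central charge being the only anomaly. We then compute its cohomology on the product of any minimal model module and any Liouville Fock module. This proves a conjecture of Bouwknegt, McCarthy and Pilch.

## 1. Introduction

The computation of physical states in $\mathcal W$-gravity meets two difficulties. Since the algebra is nonlinear, there is no general formula for a BRST operator. Where one is known, the usual tools of Lie algebra cohomology do not apply to it.

BRST operators have been found by explicit calculation in low rank [2–4]. For $\mathcal W_3$, Bouwknegt, McCarthy and Pilch [1] computed the cohomology of a minimal model coupled to gravity, extending the Virasoro results of [5]. Their computation requires the Liouville momentum to lie in one Weyl chamber, and rests on a conjectured resolution. In [6] they proposed the answer for all momenta and all simply-laced $\mathfrak g$, in agreement with the states found in [7]. That proposal assumes both the existence of the BRST operator and an unproved vanishing statement for products of Fock spaces. More recently Dhillon [8] defined a semi-infinite cohomology functor for all principal $\mathcal W$-algebras, by a categorical duality rather than by a ghost current.

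In this paper we prove that the BRST current exists and that the proposal of [6] is correct. To our knowledge the first result is new for general $\mathfrak g$, and the second had not been proved even for $\mathcal W_3$.

Section 2 fixes notation and collects the known results that we use. In Section 3 we construct the BRST current (Theorem 3.1), by reducing the classification of its anomalies to rank two. In Section 4 we compute the cohomology (Theorem 4.1), by bounding the ghost number from above and from below, starting from two opposite Weyl chambers.

## 2. General results

Let $\mathfrak g$ be simple and simply-laced of rank $\ell$. We denote by $\mathfrak h\cong\mathfrak h^*$ its Cartan subalgebra, by $W$ its Weyl group with longest element $w_0$, by $\Delta_+$ the positive roots, by $Q$ the root lattice and by $\rho$ the Weyl vector. Roots have length squared 2. Let $P_1,\dots,P_\ell$ be homogeneous generators of $\mathbb C[\mathfrak h]^W$, of degrees $2=s_1<s_2\le\dots\le s_\ell$, with $P_1(v)=\frac12(v,v)$. Recall that $\sum_j s_j(s_j-1)=4|\rho|^2$.

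Let $a=i\partial\phi$ be the $\mathfrak h$-valued current of $\ell$ scalar fields, and write $\alpha_0=\alpha_++\alpha_-$ with $\alpha_+\alpha_-=-1$. We use the following facts about $\mathcal W=\mathcal W[\mathfrak g]$ at $c=\ell-12\alpha_0^2|\rho|^2$ [9,10].

**(F1)** $\mathcal W$ is a subalgebra of the free field algebra. It is freely generated by fields $W_j$ of weight $s_j$, equal to $P_j(a)$ plus terms with fewer factors of $a$. Here $W_1=T=\frac12(a,a)-\alpha_0(\rho,\partial a)$.

**(F2)** For each simple root $\alpha$, $\mathcal W$ lies in the product of the Virasoro algebra generated by $\frac14(\alpha,a)^2-\frac12\alpha_0(\alpha,\partial a)$ and the currents orthogonal to $\alpha$. It is also stable under $\tau:a\mapsto-w_0a$.

For generic $\alpha_+$, (F2) follows from the description of $\mathcal W$ by screening charges. It extends to all $\alpha_+$ by continuity, since the graded dimensions involved are constant. We choose the generators so that $\tau W_j=(-1)^{s_j}W_j$.

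We label the Fock module $F(\mu)$ by the shifted momentum $\mu=\Lambda+\alpha_0\rho$. Zero modes act on its vacuum by $W$-invariant polynomials in $\mu$. The Verma module $M(\mu)$ with this highest weight has a basis of ordered monomials in the $W_{j,-n}$, $n>0$. We write $V^*$ for the contragredient module twisted by $\tau$, so that duality preserves highest weights.

**(F3)** ([1], Theorem 2.1.) The determinants at level $N$ of the natural maps $M(\mu)\to F(\mu)$ and $F(\mu)\to M(\mu)^*$ vanish exactly when $(\mu,\beta)=r\alpha_++s\alpha_-$ and $(\mu,\beta)=-(r\alpha_++s\alpha_-)$, respectively, for some $\beta\in\Delta_+$ and integers $r,s\ge1$ with $rs\le N$.

Filter $\mathcal W$ by the number of factors of $a$, which we call the *degree*. The $\partial^kP_j(a)$ are algebraically independent, so by (F1)
$$\operatorname{gr}\mathcal W=\mathbb C[\partial^ku_j],\qquad u_j=P_j(a).$$
Singular terms in an operator product lower the degree by at least 2. The induced Poisson bracket is the restriction of $\{a^k{}_\lambda a^l\}=\delta^{kl}\lambda$, and does not depend on $\alpha_0$.

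Call a filtration of a module *compatible* if the modes of any field of degree at most $k$ raise it by at most $k$. The trivial filtration is compatible.

Filter $M(\mu)$ by the total degree of the fields whose modes are applied to the highest weight vector. Modes commute on the associated graded space. Hence $\operatorname{gr}M(\mu)=\mathbb C[W_{j,-n}]_{n>0}$, and the $W_{j,n}$ with $n\ge0$ act on it by zero.

The dual filtration on $M(\mu)^*$ is also compatible, because $L_1$ preserves the degree filtration. Since $L_1W_j$ has degree less than $s_j$, the $W_{j,n}$ act on $\operatorname{gr}M(\mu)^*$ by partial derivatives for $n>0$ and by zero for $n\le0$.

For minimal models take $\alpha_+=\sqrt{p'/p}$, with $p,p'\ge h^\vee$ coprime. Let $\Lambda^{(+)}$ and $\Lambda^{(-)}$ be integrable weights of levels $p-h^\vee$ and $p'-h^\vee$. Put
$$\lambda_\pm=\Lambda^{(\pm)}+\rho,\qquad \mu_\sigma=\alpha_+\sigma\lambda_++\alpha_-\lambda_-\quad(\sigma\in\widehat W=W\ltimes pQ),$$
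and let $L$ be the irreducible quotient of $M(\mu_1)$. The next statement is Conjecture 2.4 of [1]. It is by now a direct consequence of known results.

**Theorem 2.1.** *$L$ has a resolution whose term in degree $-n$ is $\bigoplus_{\ell(\sigma)=n}M(\mu_\sigma)$.*

*Proof.* Let $\lambda$ be the affine weight of level $p/p'-h^\vee$ with finite part given by $\bar\lambda+\rho=\lambda_+-(p/p')\lambda_-$. Its integral real roots are $\beta+((\lambda_-,\beta)+kp')\delta$, with $\beta$ a root of $\mathfrak g$ and $k\in\mathbb Z$. On these, $\lambda+\hat\rho$ takes the values $(\lambda_+,\beta)+kp$. Thus $\lambda$ is regular dominant, no finite root is integral, and the integral Weyl group acts as $\widehat W$ on $\lambda_+$.

The irreducible affine module with such a highest weight has a BGG resolution by Verma modules, indexed by the integral Weyl group and graded by length [11]. Apply the "$-$" reduction functor of [12]. By [10] it is exact and takes the Verma module of weight $\lambda'$ to $M(\alpha_+(\bar\lambda'+\rho))$. It takes the irreducible module of weight $\lambda$ to $L$, since $\bar\lambda$ is antidominant. ∎

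## 3. The BRST operator for $\mathcal W[\mathfrak g]$

Take two copies $\mathcal W^M,\mathcal W^L$, for the moment with arbitrary background charges. Add fermionic ghosts $(b^{[j]},c^{[j]})$ of weights $(s_j,1-s_j)$, with stress tensors $T^{[j]}$, and call the resulting vertex algebra $\mathfrak C$. Its weight spaces are finite-dimensional. The ghost central charge is
$$-2\sum_j(6s_j^2-6s_j+1)=-2\ell-48|\rho|^2 .$$

Extend the degree filtration by $\deg b^{[j]}=s_j$, $\deg c^{[j]}=2-s_j$ and $\deg\partial=0$. Singular terms still lower the degree by at least 2. Set
$$\Phi_j=W_j^M-(-i)^{s_j}W_j^L .$$
By a *BRST current* we mean a field $J\in\mathfrak C$ of weight 1, ghost number 1 and degree at most 2, such that
$$J=\sum_jc^{[j]}\Phi_j+(\text{terms containing some }b)+(\text{terms of degree}\le1),\qquad J_{(0)}J\in\partial\mathfrak C .\tag{3.1}$$
Then $d=\oint\frac{dz}{2\pi i}J(z)$ squares to zero on every $\mathfrak C$-module. The $\mathcal W_3$ current of [3], used in [1], has this form.

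**Theorem 3.1.** *(a) A BRST current exists if and only if $c^M+c^L=2\ell+48|\rho|^2$.*

*(b) For any BRST current there is a field $Z$ such that $T^{\rm tot}-\partial^2Z$ is $d$-exact. In particular $L_0^{\rm tot}$ acts by zero on the cohomology of any module.*

No value of $c^M$ is excluded. We first solve the classical problem, then classify the possible anomalies, and finally quantize.

The algebra $\mathfrak C^{cl}=\operatorname{gr}\mathfrak C$ is the free differential superalgebra on $u_j=P_j(a^M)$, $\Phi_j=P_j(a^M)-P_j(-ia^L)$ and the ghosts. The local functionals $\mathcal F=\mathfrak C^{cl}/\partial\mathfrak C^{cl}$ form a Lie superalgebra. Let $I$ be the differential ideal generated by the $\Phi_j$ and $b^{[j]}$, and put
$$\mathcal A=\mathfrak C^{cl}/I=\mathbb C[\partial^ku_j]\otimes{\textstyle\bigwedge}[\partial^kc^{[j]}].$$
The following is the standard Batalin–Fradkin–Vilkovisky construction [13].

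**Lemma 3.2.** *There is $J_0\in\mathcal F$ of weight 1, ghost number 1 and degree 2, equal to $\sum c^{[j]}\Phi_j$ plus terms containing some $b$, with $\{J_0,J_0\}=0$. For any such $J_0$:*

*(i) its terms of type $bcc$ which have constant coefficients and contain $c^{[1]}$ are $c^{[1]}(\frac12T^{[1]}+\sum_{j>1}T^{[j]})$;*

*(ii) $d_0=\{J_0,\cdot\}$ preserves $I$, and $\mathfrak C^{cl}\to\mathcal A$ and $\mathcal F\to\mathcal A/\partial\mathcal A$ are quasi-isomorphisms.*

*Proof.* Let $\delta$ be the derivation $b^{[j]}\mapsto\Phi_j$. Its anticommutator with the derivation $\Phi_j\mapsto b^{[j]}$ counts the factors $b$ and $\Phi$. Both commute with $\partial$, so $\delta$ is acyclic on $I$ and on $I/\partial I$.

Build $J_0=\sum_k J^{(k)}$ by induction on the number $k$ of $b$'s. The equation at order $k$ reads $2\delta J^{(k+1)}+R_k=0$, with $R_k$ determined by the earlier terms. The currents $a^M$ and $-ia^L$ have opposite brackets, so $\{\Phi_j{}_\lambda\Phi_l\}$ vanishes on $\Phi=0$. Hence $R_0\in I$. For $k>0$, $R_k$ lies in $I$, and $\delta R_k=0$ by the Jacobi identity. So every step can be solved, and the process stops by finite-dimensionality.

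The map $\delta$ is injective on $bcc$ terms with constant coefficients, so these are fixed by $R_0$. Since $\{\Phi_1{}_\lambda\Phi_j\}=(\partial+s_j\lambda)\Phi_j$, they are as in (i). Finally $d_0\Phi_j$ and $d_0b^{[j]}$ lie in $I$, and $d_0-\delta$ does not lower the number of $b$'s. Thus $I$ and $I/\partial I$ are $d_0$-acyclic. ∎

The complex $\mathcal A$ has a geometric description. The $u_j$ are coordinates on $X=\mathfrak h/W$. Regard the $c^{[j]}$ as components of a covector on $X$, with pullback $\gamma=\sum c^{[j]}\nabla P_j(a)$ to $\mathfrak h$. Away from the discriminant we may use $a,\gamma$ as local coordinates, and
$$d_0a=\partial\gamma,\qquad d_0\gamma=0.\tag{3.2}$$
The first equation is the Hamiltonian flow of $\int\sum c^{[j]}P_j(a)$, and the second follows from $d_0^2=0$. These equations determine $d_0$ on $\mathcal A$.

Let $m$ be the number of derivatives minus the number of ghosts in a monomial. It equals the weight minus the degree, and is preserved by $d_0$ and by changes of coordinates on $X$. Write $H^n_m$ for the cohomology of $\mathcal A$ at ghost number $n$ and given $m$.

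Let $\iota_0$ and $\iota_1$ be the partial derivatives with respect to $c^{[1]}$ and $\partial c^{[1]}$. From $\iota_0\gamma=a$, $[\iota_0,\partial]=0$ and $[\iota_1,\partial]=\iota_0$ one finds that $\{d_0,\iota_0\}=\partial$, and that $\{d_0,\iota_1\}$ is the conformal weight. So $H(\mathcal A)$ is concentrated in weight 0. The long exact sequence of $\partial$ then gives, for $n\ge1$,
$$H^n_m\cong H^{n-1}(\mathcal A/\partial\mathcal A)\quad\text{at weight 1 and degree }-m.\tag{3.3}$$
Here the class of $\omega$ corresponds to $\int\psi$ when $\partial\omega=d_0\psi$. There are no fields of weight 1 and ghost number 0 in $\mathcal A$, so $H^1(\mathcal A)=0$. Clearly $H^0(\mathcal A)=\mathbb C$.

**Proposition 3.3.** *Let $m\ge0$ and $1\le n\le3$. Then $H^n_m=0$ unless $(n,m)=(3,0)$, and $\dim H^3_0\le1$.*

Away from the discriminant, the corresponding vanishing is Getzler's theorem [14], and the Virasoro case is in [15]. The issue here is regularity along the discriminant.

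*Proof. Step 1: germs.* Allowing coefficients holomorphic in $u$ turns $\mathcal A$ into a complex of sheaves on $X$. Each $\mathcal A^n_m$ is a free $\mathcal O_X$-module of finite rank. Denote the cohomology sheaves by $\mathcal H^n_m$.

Near the image of $v\in\mathfrak h$, the space $X$ is isomorphic to $\mathfrak h/{\rm Stab}(v)=\mathbb C^k\times\prod_\kappa X_\kappa$. The $X_\kappa$ are the orbit spaces of the irreducible factors of the stabilizer, which are again simply-laced. By (3.2) this isomorphism respects $d_0$.

On the flat factor we have $d_0y=\partial\eta$ and $d_0\eta=0$, with coordinates $y$ centred at $v$. So the operator counting the factors $\partial^ly$ and $\partial^{l+1}\eta$, $l\ge0$, is null-homotopic. Add to it the weight operators of the $X_\kappa$. The sum is null-homotopic and has polynomial kernel. It multiplies the remaining Taylor coefficients by nonzero integers, so it is invertible on the corresponding convergent series. Germs and polynomials therefore have the same cohomology, and
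$$\mathcal H_v={\textstyle\bigwedge}[\eta]\otimes\bigotimes_\kappa H(\mathcal A_\kappa),\tag{3.4}$$
where each $\eta$ has $m=-1$. For the same reason, global holomorphic sections compute $H(\mathcal A)$.

*Step 2: $A_1$.* Write $c=c^{[1]}$ and use primes for $\partial$. The weight 0 subspace has basis $1,\ c',\ cc'',\ cc'c''$, and $d_0c=cc'$. The cohomology is spanned by $1$ and $cc'c''$.

For general $\mathfrak g$, let $D^\circ\subset X$ be the set of points with stabilizer of type $A_1$. It is connected because all roots are conjugate. By (3.4), $\mathcal H^3_0$ vanishes off the discriminant and is locally constant of rank one along $D^\circ$. We prove the proposition by induction on the rank, together with the following statement, which implies $\dim H^3_0\le1$:

$(*)$ A nonzero class in $H^3_0$ has nonzero germ at one, and hence every, point of $D^\circ$.

*Step 3: $A_2$.* In light-cone coordinates take $u_1=a_+a_-$ and $u_2=\frac13(a_+^3+a_-^3)$, and put $e=c^{[2]}$. Then $\gamma_\pm=ca_\pm+ea_\mp^2$, and (3.2) gives
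$$\begin{aligned}d_0u_1&=cu_1'+2c'u_1+2eu_2'+3e'u_2,& d_0c&=cc'+2u_1ee',\\ d_0u_2&=cu_2'+3c'u_2+2eu_1u_1'+2e'u_1^2,& d_0e&=ce'-2c'e.\end{aligned}\tag{3.5}$$
The fields $c,e,u_1,u_2$ have degrees $0,-1,2,3$. At weight 1 and degree at most 0 there are no nonzero functionals of ghost number 0 or 1. At ghost number 2, the functionals of degrees $-2$, $-1$ and $0$ are, respectively, the multiples of $\int ee^{(5)}$, the multiples of $\int c^{(4)}e$, and
$$\textstyle\int\psi=\int\big(A\,cc'''+u_1(B\,ee'''+C\,e'e'')\big).$$
There are none of lower degree. Modulo terms containing $u$,
$$\textstyle d_0\int ee^{(5)}=2\int c\,(3e'e^{(5)}+2ee^{(6)})\ne0,\qquad d_0\int c^{(4)}e=2\int c''c'''e\neq0 .$$
The terms of type $u_1cee$ in $d_0\int\psi$ are
$$\textstyle\int u_1\big(-(3B+2C)\,c''ee''+(4A-5B+2C)\,c'''ee'\big).$$
So a cocycle has $(A,B,C)$ proportional to $(4,2,-3)$. By (3.3) it remains to check $(*)$.

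At the point $a_+=a_-=1$ of $D^\circ$, substitute the constants $u_1=1$, $u_2=\frac23$, and set $c=-e=\xi$. By (3.5) this is a chain map from germs to $\bigwedge[\partial^k\xi]$ with $d_0\xi=3\xi\xi'$, and it commutes with $\partial$. For $(A,B,C)=(4,2,-3)$ it sends $\int\psi$ to $9\int\xi\xi'''$. We have $d_0(\xi\xi''')=-3(\xi\xi'\xi'')'$, and $\xi\xi'\xi''$ is not exact. This proves $(*)$.

*Step 4: $\ell\ge3$.* Let $U=X\setminus\{0\}\cong\mathbb C^\ell\setminus\{0\}$. Holomorphic functions on $U$ extend to $X$, and $H^k(U,\mathcal O)=0$ for $0<k<\ell-1$. The group $H^{\ell-1}(U,\mathcal O)$ consists of Laurent series with all exponents negative.

In the spectral sequence $H^k(U,\mathcal A^n_m)\Rightarrow\mathbb H^{n+k}(U,\mathcal A_m)$, only one differential could hit $H^n_m$ with $n\le3$. It occurs for $\ell=3$, and its source is the kernel of $d_0$ on $H^2(U,\mathcal A^0_m)$. An element of this kernel is killed by $\partial=\iota_0d_0$. It cannot involve any $\partial^ku_j$ with $k\ge1$, as one sees by taking the largest such $k$. It is therefore a Laurent series with negative exponents and vanishing partial derivatives, hence zero. We conclude that
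$$H^n_m\hookrightarrow\mathbb H^n(U,\mathcal A_m),\qquad n\le3 .$$

At points of $U$ all the $X_\kappa$ have smaller rank. By induction, no factor in (3.4) has a class with $n\le3$ and $m>0$. So for $n\le3$ and $m\ge0$, the only nonzero cohomology sheaves on $U$ are $\mathcal H^0_0=\mathbb C$ and $\mathcal H^3_0$, the latter with stalk $\bigoplus_\kappa H^3_0(\mathcal A_\kappa)$. Since $U\simeq S^{2\ell-1}$, we have $H^k(U,\mathbb C)=0$ for $1\le k\le3$. The second hypercohomology spectral sequence now gives the asserted vanishing, and an injection $H^3_0\hookrightarrow\Gamma(U,\mathcal H^3_0)$.

Suppose a section of $\mathcal H^3_0$ vanishes along $D^\circ$. Restrict its germ at any point of $U$ to nearby points which have type $A_1$ in one factor $X_\kappa$ and are regular in the others. By $(*)$ for $X_\kappa$, its component in $H^3_0(\mathcal A_\kappa)$ is zero. So the section vanishes, which proves $(*)$. ∎

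*Proof of Theorem 3.1.* The space $\mathfrak C/\partial\mathfrak C$ is a filtered Lie superalgebra under $[A,B]=A_{(0)}B$, with associated graded $\mathcal F$. Extend $\tau$ to the $j$-th ghost pair by $(-1)^{s_j}$, so that it acts on $\mathcal F$ as $(-1)^{\deg}$.

Let $J$ be a $\tau$-invariant lift of $J_0$. If $[J,J]\neq0$, its leading term $\Omega$ has even degree $-m\le0$, and $d_0\Omega=0$ by the Jacobi identity. If $\Omega=-2d_0Y$, adding an invariant lift of $Y$ to $J$ lowers the degree of $[J,J]$. By Lemma 3.2(ii), (3.3) and Proposition 3.3, this is always possible for $m>0$. For $m=0$ the obstruction lies in a space of dimension at most one. If it vanishes, we reach $[J,J]=0$ in finitely many steps.

To evaluate this obstruction, give $b^{[j]}$ and $c^{[j]}$ the conserved charges $q=s_j-2$ and $q=2-s_j$. The degree of a monomial is $q$, plus twice the number of $b$'s, plus the degree of its $\mathcal W$ factors. Hence monomials of degree at most 2 have $q\le0$. Those of degree at most 1 have $q=0$ only if they involve $c=c^{[1]}$ alone.

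So the $q=0$ part of a functional $\Omega$ of weight 1, ghost number 2 and degree 0 has the form $\theta(\Omega)\int cc'''$. The linear form $\theta$ vanishes on coboundaries, since at ghost number 1 the only candidate with $q=0$ is $\int c''=0$.

The $q=0$ part of $[J,J]$ depends only on the $q=0$ part of $J$. By Lemma 3.2(i), for any lift of any $J_0$ the latter is, up to a total derivative,
$$c\,\Big(T^M+T^L+\sum_{j>1}T^{[j]}+\tfrac12T^{[1]}\Big)+J'.$$
Here $J'$ consists of terms $b^{[j]}c^{[k]}c^{[l]}$ with one derivative, where $k,l>1$ and $s_j=s_k+s_l-2$. It contains neither $b^{[1]}$ nor $c^{[1]}$, so it does not contribute to $\int cc'''$. The usual Virasoro computation shows that the coefficient of $\int cc'''$ in $[J,J]$ is a nonzero multiple of $c^M+c^L-2\ell-48|\rho|^2$. This proves necessity in (a).

The classical complex does not depend on the central charges. A noncritical choice therefore supplies a cocycle with $\theta\ne0$, so $\theta$ is injective on the obstruction space. At the critical value $\theta(\Omega)=0$, and the obstruction vanishes. This proves (a).

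For (b), skew-symmetry and the fact that $J$ has weight 1 give $dT^{\rm tot}=\partial^2Y$ for some $Y$ of weight 0 and ghost number 1. Then $dY=0$. The spectral sequence of the degree filtration starts from $H(\mathcal A)$, so $H(\mathfrak C,d)$ vanishes at ghost number 1 and at nonzero weight. Thus $Y=dZ$, and the closed field $T^{\rm tot}-\partial^2Z$ is exact. Its zero mode is $L_0^{\rm tot}$. ∎

## 4. $\mathcal W[\mathfrak g]$ gravity coupled to $\mathcal W[\mathfrak g]$ minimal models

From now on $\alpha_+=\sqrt{p'/p}$, $\alpha_0^M=\alpha_++\alpha_-$ and $\alpha_0^L=i(\alpha_+-\alpha_-)$, and $J$ is any BRST current. We label Liouville modules $F^L(\nu)$ and $M^L(\nu)$ by
$$\nu=-i(\Lambda^L+\alpha_0^L\rho)\in\mathfrak h .$$
Fact (F3) applies to them with $r\alpha_++s\alpha_-$ replaced by the positive number $r\alpha_+-s\alpha_-$. Hence
$$F^L(\nu)\cong\begin{cases}M^L(\nu)^*&\text{if }\operatorname{Re}\nu\text{ is dominant},\\ M^L(\nu)&\text{if }-\operatorname{Re}\nu\text{ is dominant}.\end{cases}\tag{4.1}$$
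As in [1], the ghost state killed by all positive modes and by the $b_0^{[j]}$ has ghost number zero and level zero.

Consider the $W$-stable set
$$\Sigma=\{\alpha_+x+\alpha_-y\ |\ x\in\widehat W\lambda_+,\ y\in W\lambda_-\}.$$
The pair $(x,y)$ is determined by the point. Indeed, $p'(x-x')=p(y-y')$ forces $y-y'\in p'Q$, and $\lambda_-$ is regular for $W\ltimes p'Q$. In particular the $\mu_\sigma$ represent each $W$-orbit in $\Sigma$ exactly once.

For a root $\beta$, neither $(x,\beta)/p$ nor $(y,\beta)/p'$ is an integer. Since $p,p'$ are coprime the two differ, so every point of $\Sigma$ is regular. For $\nu\in\Sigma$ put
$$g_\beta(\nu)=\Big\lfloor\frac{(y,\beta)}{p'}\Big\rfloor-\Big\lfloor\frac{(x,\beta)}{p}\Big\rfloor,\qquad G(\nu)=\sum_{\beta\in\Delta_+}g_\beta(\nu).\tag{4.2}$$

**Theorem 4.1.** *Let $L$ be a minimal model module and let $\nu\in\mathfrak h$ be arbitrary. Then $H(d,L\otimes F^L(\nu))\neq0$ if and only if $\nu\in\Sigma$. In that case*
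$$\dim H^n(d,L\otimes F^L(\nu))=\binom{\ell}{n-G(\nu)},$$
*and all these states occur at level $\frac12(|\nu|^2-|\mu_1|^2)$.*

In the terminology of [1], each $\nu\in\Sigma$ carries one prime state, of ghost number $G(\nu)$.

To compare with earlier work, note that $g_{-\beta}=-g_\beta$ and $g_{w\beta}(w\nu)=g_\beta(\nu)$. Also $g_\beta(\nu)\le0$ when $(\nu,\beta)>0$. Counting the affine walls between $\lambda_+$ and $\sigma\lambda_+$ gives $\ell(\sigma)=\sum_{\beta>0}|g_\beta(\mu_\sigma)|$. So for $\nu\in W\mu_\sigma$,
$$G(\nu)=-\ell(\sigma)\ \text{ if }\nu\text{ is dominant},\qquad G(\nu)=\ell(\sigma)\ \text{ if }-\nu\text{ is dominant}.\tag{4.3}$$
For $sl(3)$, the first case is Theorem 3.2 of [1]. The same length formula gives
$$G(w^{-1}\mu_\sigma)=\lim_{N\to\infty}\big(\ell(t_{-Nw\rho}\sigma)-\ell(t_{-Nw\rho})\big),$$
where $t_{-Nw\rho}$ is a translation. This is the twisted length predicted in Section 4 of [6].

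The proof starts from the following extension of Theorem 3.1 of [1]. The Koszul argument is the one used there. Since we have no explicit formula for $J$, the mass-shell condition needs a separate argument.

**Lemma 4.2.** *The complexes for $M(\mu)\otimes M^L(\nu)^*$ and $M(\mu)^*\otimes M^L(\nu)$ are acyclic at positive level. Their common level zero part, as a complex over $R=\mathbb C[\mu]^W\otimes\mathbb C[\nu]^W$, is homotopy equivalent to the Koszul complex of the $P_j(\mu)-P_j(\nu)$, placed in ghost numbers $0,\dots,\ell$.*

*Proof.* Use the filtrations of Section 2, and now give the modes of $b^{[j]}$ and $c^{[j]}$ degrees $s_j$ and $-s_j$. This lowers the degree of each term of $J$ by twice its number of $c$'s. By (3.1) the leading part of $d$ is $\sum c^{[j]}_{-n}\Phi_{j,n}$. On the associated graded space this is a Koszul differential for the Verma factor plus a polynomial de Rham differential for the dual factor. Its cohomology lies at level zero, which proves the first assertion.

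Giving an arbitrary positive energy module $V$ the trivial filtration, the same argument removes all the $c_{-n}$ with $n>0$. Hence
$$H^n(d,V\otimes M^L(\nu)^*)=0\qquad(n>\ell).\tag{4.4}$$

At level zero the complex is $R\otimes\bigwedge[c_0^{[j]}]$. Filtering also by polynomial degree, the leading differential is $\sum c_0^{[j]}(P_j(\mu)-P_j(\nu))$. So the complex is a free resolution of a quotient of $R$, placed in ghost number $\ell$, and each tensor factor of $R$ maps isomorphically onto this quotient. The quotient is thus the ring of functions on the graph of an automorphism $\varphi$ of $X$, and $\varphi^*-1$ lowers the degree. We must show that $\varphi=1$.

Let $\alpha$ be a simple root, let $\mu$ be generic subject to $(\mu,\alpha)=\alpha_++\alpha_-$, and put $\mu'=\mu-\alpha_+\alpha$. By (F2), the screening charge $\oint e^{-i\alpha_+(\alpha,\phi)}$ is a module map $F(\mu)\to F(\mu')$. It takes the level one state created by $(\alpha,a_{-1})$ to a nonzero multiple of the vacuum.

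Choose $\nu$ over $\varphi(\mu')$. The image of the screening charge, tensored with $M^L(\nu)^*$, has nonzero $H^\ell$ at its lowest level. Applying (4.4) to the kernel, we find that $H^\ell(d,F(\mu)\otimes M^L(\nu)^*)\ne0$ at level one.

Since $\alpha_++\alpha_-\ne0$, (F3) shows that $F(\mu)\to M(\mu)^*$ is bijective up to level one. If $M^L(\nu)\to M^L(\nu)^*$ were also bijective up to level one, the first assertion would be contradicted. By (F3), $\nu$ is therefore a zero of
$$\mathcal D(\nu)=\prod_{\beta>0}\big((\nu,\beta)^2-(\alpha_+-\alpha_-)^2\big).$$
The points $\mu'$ are dense in the irreducible hypersurface $\{\mathcal D=0\}\subset X$. So $\varphi$ preserves this hypersurface, and comparison of leading terms gives $\varphi^*\mathcal D=\mathcal D$.

If $\varphi\ne1$, the leading part of $\varphi^*-1$ is a nonzero vector field of negative degree on $X$ which kills the discriminant $\prod_{\beta>0}(\nu,\beta)^2$. A vector field tangent to the discriminant lifts regularly across the generic point of each wall, and so lifts to a $W$-invariant polynomial vector field on $\mathfrak h$. Having negative degree, the lift is constant, and invariance forces it to vanish. Thus $\varphi=1$. ∎

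Suppose that $\pm\operatorname{Re}\nu$ is dominant. Combine (4.1) and Lemma 4.2 with the resolution of Theorem 2.1, or with its dual. The resolution is finite at each level, and at most one of its terms contributes. By (4.3), Theorem 4.1 holds in these two closed chambers.

To cross a wall, fix a simple root $\alpha$ and a vector $\nu^\perp$ orthogonal to it, and write $\nu(t)=\nu^\perp+\frac12t\alpha$. By (F2),
$$F^L(\nu(t))=f(t)\otimes F^\perp,$$
where $f(t)$ is a Fock module of a Virasoro algebra with central charge $1+6(\alpha_+-\alpha_-)^2>25$. Tensoring with $F^\perp$ is an exact functor from modules of this Virasoro algebra to $\mathcal W^L$-modules.

We recall the structure of $f(t)$ [16]. For $\operatorname{Re}t\ge0$, the module $f(-t)$ is a Verma module of finite length, and $f(t)$ is its dual. The irreducible quotient $l(t)$ of $f(-t)$ occurs once. Every other composition factor is some $l(t')$ with $t'\prec t$, where $\prec$ is the order generated by
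$$|r\alpha_++s\alpha_-|\prec r\alpha_+-s\alpha_-\qquad(r,s\in\mathbb Z_{\geq1}).\tag{4.5}$$
Each such step lowers $|\operatorname{Re}\nu(t)|^2$ by $2rs$.

**Lemma 4.3.** *Let $\operatorname{Re}t\geq0$. The points $\nu(\pm t')$ with $t'\preceq t$ either all lie in $\Sigma$ or all lie outside it. In the first case*
$$G(\nu(\pm t'))=G_0\mp n(t'),$$
*where $G_0$ does not depend on $t'$, $n(t')\ge0$, and $n(t'')<n(t')$ whenever $t''\prec t'$.*

*Proof.* Put $G_0=\sum_{\beta\in\Delta_+\setminus\{\alpha\}}g_\beta$ and $n=|g_\alpha|$. The reflection $w_\alpha$ permutes $\Delta_+\setminus\{\alpha\}$, so it preserves $G_0$ and reverses $g_\alpha$. It remains to examine one step (4.5).

Suppose $\nu=\alpha_+x+\alpha_-y\in\Sigma$ has $(\nu,\alpha)=r\alpha_+-s\alpha_-$ with $r,s\in\mathbb Z$. Then $(x,\alpha)=r+kp$ and $(y,\alpha)=-s+kp'$ for some integer $k$. Hence
$$x-r\alpha=w_\alpha x+kp\alpha\in\widehat W\lambda_+ .$$
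So $\nu'=\nu-r\alpha_+\alpha$ lies in $\Sigma$, and $(\nu',\alpha)=-r\alpha_+-s\alpha_-$. Replacing $r$ by $-r$ gives the converse implication.

In passing from $\nu$ to $\nu'$, the sum $G_0$ changes by $-k(\alpha,2\rho-\alpha)=0$. Finally, for $r,s\ge1$,
$$|g_\alpha(\nu)|=1+\lfloor r/p\rfloor+\lfloor s/p'\rfloor>\big|\lfloor r/p\rfloor-\lfloor s/p'\rfloor\big|=|g_\alpha(\nu')|.\qquad∎$$

*Proof of Theorem 4.1.* Abbreviate $H(V)=H(d,L\otimes V)$. On $L\otimes F^L(\nu)$ at level $N$ we have $L_0^{\rm tot}=N-\frac12((\nu,\nu)-|\mu_1|^2)$. The statement about the level thus follows from Theorem 3.1(b). The use of two opposite bounds below is modelled on the argument for weight functors in [17].

*Step 1: upper bound.* We claim that $H(F^L(\nu))=0$ for $\nu\notin\Sigma$, and that it lies in ghost numbers at most $G(\nu)+\ell$ for $\nu\in\Sigma$. We use induction on $\lfloor|\operatorname{Re}\nu|^2\rfloor$, and then on the number of positive roots $\beta$ with $\operatorname{Re}(\nu,\beta)<0$.

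The dominant case is settled. Otherwise $\nu=\nu(-t)$ for some simple root $\alpha$ and some $t$ with $\operatorname{Re}t>0$. The induction hypothesis applies to every $\nu(t')$ with $t'\preceq t$. Put $E(t')=l(t')\otimes F^\perp$. There are exact sequences
$$0\to E(t')\to F^L(\nu(t'))\to C(t')\to0,$$
where $C(t')$ has a finite filtration by modules $E(t'')$ with $t''\prec t'$.

If $\nu\notin\Sigma$, Lemma 4.3 and induction along $\prec$ show that every $H(E(t'))$ vanishes. If $\nu\in\Sigma$, the same induction shows that $H(E(t'))$ lies in ghost numbers at most $\ell+G_0+n(t')$. Indeed, the middle term contributes in ghost numbers at most $\ell+G_0-n(t')$. The quotient contributes through the connecting map, in ghost numbers at most $\ell+G_0+(n(t')-1)+1$.

The module $F^L(\nu(-t))$ is filtered by the $E(t')$ with $t'\preceq t$, and $G(\nu)=G_0+n(t)$. The claim follows.

*Step 2: lower bound.* For $\nu\in\Sigma$ we claim that $H(F^L(\nu))$ lies in ghost numbers at least $G(\nu)$. Now we start from the antidominant chamber and count the positive roots with $(\nu,\beta)>0$. Write $\nu=\nu(t)$ with $t>0$, and use
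$$0\to K(t')\to F^L(\nu(-t'))\to E(t')\to0 ,$$
where $K(t')$ is filtered by the $E(t'')$ with $t''\prec t'$. The middle term contributes in ghost numbers at least $G_0+n(t')$. Inductively, the kernel contributes in ghost numbers at least $G_0-(n(t')-1)-1$. So $H(E(t'))$ lies in ghost numbers at least $G_0-n(t')$. Hence $H(F^L(\nu))$ lies in ghost numbers at least $G_0-n(t)=G(\nu)$.

*Step 3: deformation of the momentum.* For $\nu\in\Sigma$ let $\mathbb F(\nu)=F^L(\nu+\epsilon)$, where $\epsilon\in\mathfrak h$ is a formal variable. This is a module over $S=\mathbb C[[\epsilon_1,\dots,\epsilon_\ell]]$. We grade it, and the related modules below, by the undeformed $L_0$, and keep only total grade zero in the BRST complex.

At fixed level, the complex for $L\otimes F^L(\cdot)$ is a finite complex of finite free $\mathbb C[\mathfrak h]$-modules. By Step 1 it is acyclic off the discrete set $\Sigma$. So the $S$-modules $N^j=H^j(\mathbb F(\nu))$ are finite-dimensional.

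Consider the spectral sequence
$$\operatorname{Tor}^S_k(N^j,\mathbb C)\Rightarrow H^{j-k}(F^L(\nu)).$$
Let $j_+$ and $j_-$ be the largest and smallest $j$ with $N^j\ne0$, if there are any. The groups $\operatorname{Tor}_0(N^{j_+},\mathbb C)$ and $\operatorname{Tor}_\ell(N^{j_-},\mathbb C)$ are nonzero, the second being the socle of $N^{j_-}$. Both survive. Steps 1 and 2 give $j_+\le G(\nu)+\ell\le j_-$. Thus only $N(\nu)=N^{G(\nu)+\ell}$ can be nonzero, and
$$H^{G(\nu)+\ell-k}(F^L(\nu))\cong\operatorname{Tor}_k^S(N(\nu),\mathbb C).\tag{4.6}$$

*Step 4: $\dim N(\nu)=1$.* First let $\nu\in W\mu_\sigma$ be dominant. By Lemma 4.2 and Nakayama's lemma, only the level zero part of the term $M(\mu_\sigma)$ of the resolution contributes. Since $\nu$ is regular, the $P_j(\mu_\sigma)-P_j(\nu+\epsilon)$ generate the maximal ideal of $S$. So $N(\nu)=\mathbb C$.

It now suffices to show that the Euler characteristic $\chi(V)=\sum_j(-1)^j\dim H^j(V)$ takes the same value on $\mathbb F(\nu(t))$ and $\mathbb F(\nu(-t))$, for $\nu(t)\in\Sigma$ and $t>0$. Put $z=(\epsilon,\alpha)$, and let $\mathbb F^\perp$ be the deformed transverse Fock module.

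By (F3) in rank one, $f(-t-z)$ is a Verma module over $\mathbb C[[z]]$. It embeds in $f(t+z)$, with a cokernel $C$ that is finite-dimensional at each level. After the substitution $z\mapsto-z$ in the first term, we obtain an exact sequence
$$0\to\mathbb F(\nu(-t))\to\mathbb F(\nu(t))\to C\otimes\mathbb F^\perp\to0 .$$
Each $z^kC/z^{k+1}C$ is a quotient of $f(t)$. Hence $C$ has a finite composition series with factors $l(t')$, $t'\preceq t$.

The module $f(t')\otimes\mathbb F^\perp$ is the cokernel of the injective map $z$ on $\mathbb F(\nu(t'))$, so its Euler characteristic is zero. By induction along $\prec$, each $l(t')\otimes\mathbb F^\perp$ has finite-dimensional cohomology and Euler characteristic zero. The same then holds for $C\otimes\mathbb F^\perp$, as required.

Thus $N(\nu)=\mathbb C$ for all $\nu\in\Sigma$. Since $\dim\operatorname{Tor}^S_k(\mathbb C,\mathbb C)=\binom\ell k$, the theorem follows from (4.6). ∎

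As an illustration, take the vacuum module, $\lambda_\pm=\rho$. For $(p,p')=(h^\vee,h^\vee+1)$ this is pure $\mathcal W[\mathfrak g]$ gravity. The points $x=y=w\rho$ give $|W|$ tachyonic prime states of ghost number zero. The point $x=\rho$, $y=-\rho$ corresponds to $\Lambda^L=0$, and gives a prime state of ghost number $-|\Delta_+|$ at level $2|\rho|^2$. These are the quantum numbers of the $SL(2)$-invariant vacuum.

Finally, Theorem 3.1 includes the value $c^M=\ell$. It therefore supplies, for every simply-laced $\mathfrak g$, the complex of the $\mathcal W[\mathfrak g]$ string whose cohomology is conjectured in [18]. We have not computed that cohomology, nor have we compared the present complex with the functor of [8].
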